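# Uniform Sobolev inequalities on compact manifolds and the Fourier restriction conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shao and Yao proved uniform $L^p\to L^q$ resolvent estimates on every compact Riemannian manifold for part of the Euclidean range of exponents, and asked whether their range is sharp. We prove that it is sharp when the spectral parameter ranges outside a fixed parabola. If the parabola may depend on the manifold, the answer changes: the estimates hold on all compact $n$-manifolds in the full Kenig–Ruiz–Sogge range if and only if Stein's restriction conjecture holds for $S^{n-1}$. In that case the worst-case width of the parabola is comparable to the maximal Lyapunov exponent of the geodesic flow times an explicit function of $q$. Known restriction theorems then give estimates beyond the Shao–Yao range on every compact manifold.

## 1. Introduction

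Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge3$. Put
$$P=\sqrt{-\Delta_g},\qquad \mathcal R_{\lambda,\mu}=(P^2-(\lambda+i\mu)^2)^{-1}.$$
The uniform Sobolev inequality outside the parabola of width $\mu_0>0$ is
$$\sup_{\lambda\ge1,\ |\mu|\ge\mu_0}\|\mathcal R_{\lambda,\mu}\|_{L^p(M)\to L^q(M)}<\infty,\qquad \frac1p-\frac1q=\frac2n. \tag{1.1}$$
By duality and conjugation it suffices to consider $q\le \frac{2n}{n-2}$ and $\mu>0$. Write
$$d=n-1,\qquad q_*=\frac{2n}{n-1},\qquad q_c=\frac{2(n+1)}{n-1}.$$

### Previous results

On $\mathbb R^n$, Kenig, Ruiz and Sogge [KRS] proved the uniform estimate for $q>q_*$, and this range is sharp.

After work of Shen [Sh] on tori, Dos Santos Ferreira, Kenig and Salo [DKS] proved (1.1) on every $M$ for $q=\frac{2n}{n-2}$. Bourgain, Shao, Sogge and Yao [BSSY] showed that a parabola must be excluded on Zoll manifolds. Shao and Yao [SY] proved (1.1) on every $M$ for $q\ge q_c$. To my knowledge, this is still the best range known for general manifolds. Related results on the line of duality are in [FS, Cu].

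The remaining range $q_*<q<q_c$ is known on round spheres (Huang and Sogge [HS]) and on tori (Blair, Huang, Sire and Sogge [BHSS]). Shao and Yao asked whether their range is sharp for general manifolds; see also [KL]. The authors of [BHSS] asked whether the full Euclidean range holds universally. We address both questions.

### New results

Define the *critical width*
$$\mu_*(M,q)=\inf\{\mu_0>0:\text{(1.1) holds}\}\in[0,\infty].$$
The Shao–Yao theorem says that $\mu_*=0$ for $q\ge q_c$. Let $\Phi_t$ be the Hamiltonian flow of $|\xi|_g$, and put
$$\Lambda(M)=\lim_{t\to\infty}\frac1t\log\sup_{S^*M}\|d\Phi_t\|,\qquad \gamma(q)=\frac{n+1}{q}-\frac{n-1}{2}.$$
Thus $\gamma(q)>0$ exactly when $q<q_c$.

**Theorem A.** There is $c_n>0$ such that, for every $\Lambda>0$, there is a smooth metric on $S^n$ with $\Lambda(S^n,g)=\Lambda$ and
$$\sup_{\lambda\ge1}\|\mathcal R_{\lambda,\mu}\|_{p\to q}=\infty\qquad\text{whenever } q_*<q<q_c,\quad 0<\mu<c_n\gamma(q)\Lambda.$$

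In particular, (1.1) with $\mu_0=1$ holds on every $M$ only if $q\ge q_c$. So the Shao–Yao range is sharp, and the bounds of [HS] are not universal.

It remains to decide whether a wider parabola restores the estimate. Let
$$Eh(X)=\int_{S^{n-1}}e^{iX\cdot\omega}h(\omega)\,d\omega.$$
The restriction conjecture asserts that $E:L^\infty(S^{n-1})\to L^q(\mathbb R^n)$ is bounded for all $q>q_*$.

**Theorem B.** Let $q_*<q<q_c$. If $\mu_*(M,q)<\infty$ for every smooth metric on $M=S^n$, then $E:L^\infty\to L^q$ is bounded.

**Theorem C.** Let $q_*\le q_0<q_c$, and suppose that $E:L^\infty\to L^q$ is bounded for all $q>q_0$. Let $q_0<q<q_c$ satisfy
$$n^2\Big(\frac1{q_*}-\frac1{q_0}\Big)\frac{\gamma(q)}{\gamma(q_0)}<1. \tag{1.2}$$
Then every closed $n$-manifold satisfies
$$\mu_*(M,q)\le C_n\frac{\gamma(q)}{\gamma(q_0)}\Lambda(M).$$

Condition (1.2) is automatic when $q_0=q_*$. Hence Theorems B and C give the following.

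**Corollary 1.** For each $n\ge3$ the following are equivalent.

1. The restriction conjecture holds for $S^{n-1}$.
2. $\mu_*(M,q)<\infty$ for every closed $n$-manifold and all $q_*<q<q_c$.
3. $\mu_*(M,q)\le C_n\gamma(q)\Lambda(M)$ for every such $M$ and $q$.

By Theorem A, the bound in (3) is optimal apart from the value of $C_n$.

Wang and Wu [WW] proved the hypothesis of Theorem C with $q_0=\frac{22}7$ for $n=3$, and with $q_0=\frac{154n+6}{77n-95}$ in general. For these values (1.2) is automatic when $n\le7$. In every dimension it holds when $q$ is close to $q_c$.

**Corollary 2 (unconditional).** Every closed $n$-manifold satisfies $\mu_*(M,q)\le C_n\gamma(q)\Lambda(M)$ for $q_n<q<q_c$, where $q_n<q_c$ depends only on $n$. One can take $q_3=\frac{22}7$, and $q_n=\frac{154n+6}{77n-95}$ for $4\le n\le7$. If $\Lambda(M)=0$, as on Zoll manifolds, then (1.1) holds in this range for every $\mu_0>0$.

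A proof of the restriction conjecture for $n=3$ is given in the preprint [OA], and a proof for all $n$ is claimed in [Ch]. I have not verified these preprints, and none of the statements above depends on them. Combined with [OA], Corollary 1 gives the full Kenig–Ruiz–Sogge range on every closed three-manifold, outside a parabola of width $O(\Lambda)$.

### Method

Theorems A and B use metrics in which the geodesics from one point refocus in a prescribed way. Such metrics, and the role of their return maps, are familiar from [Be] and [STZ].

Theorem C is not a formal transplantation, because the analogue of the restriction conjecture for Riemannian distance phases is false [MS]. We use the fact that a wave issued from a point lives on a Lagrangian manifold. We cut each geodesic beam according to its distance from conjugate points. The beams that overlap on one piece form few clusters, and each cluster is narrow enough for the Euclidean estimate to apply.

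The clusters are counted with the Yomdin–Gromov lemma, which Katz and Rogers [KR] used in the Kakeya problem. This costs a factor $\lambda^\delta$, which we remove by adapting Tao's sparse-ball argument [Ta].

We use throughout the identity
$$\mathcal R_{\lambda,\mu}=\frac{i}{\lambda+i\mu}\int_0^\infty e^{i\lambda t-\mu t}\cos tP\,dt. \tag{1.3}$$

## 2. Proofs of Theorems A and B

### Isolating one time

Fix $\beta\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac14,\frac14]$. For $y_0\in M$ and $\tau\ge1$, put
$$K_{\tau,\lambda}=\int\beta(t-\tau)e^{it(\lambda-P)}\delta_{y_0}\,dt.$$

**Lemma 2.1.** Suppose that $\sup_{\lambda\ge1}\|\mathcal R_{\lambda,\mu}\|_{p\to q}<\infty$ for some $\mu>0$. Then, with $C$ independent of $\tau$,
$$\limsup_{\lambda\to\infty}\lambda^{n/q-d}\|K_{\tau,\lambda}\|_q\le Ce^{\mu\tau}.$$

*Proof.* The resolvent bound extends to all real $\lambda$, by elliptic regularity for $|\lambda|\le1$ and by conjugation for $\lambda\le-1$. Write
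$$\beta(t-\tau)e^{\mu t}=\int k_\tau(\lambda')e^{i\lambda't}\,d\lambda',\qquad |k_\tau(\lambda')|\lesssim e^{\mu\tau}\langle\lambda'\rangle^{-3}.$$
By (1.3),
$$\Big\|\int\beta(t-\tau)e^{i\lambda t}\cos tP\,dt\Big\|_{p\to q}\lesssim\lambda e^{\mu\tau}.$$
Apply this operator to $\varphi(P/\lambda)\delta_{y_0}$, where $\varphi\in C_c^\infty(0,\infty)$ equals $1$ near $1$. The input has $L^p$ norm $O(\lambda^{n/p'})$, and the output is $\frac12K_{\tau,\lambda}+O_\tau(\lambda^{-\infty})$. Finally, $1+n/p'=d-n/q$. ∎

### The metrics

Let $\psi\in C^\infty(S^d;\mathbb R)$ have small $C^2$ norm. Let $\kappa$ be a diffeomorphism of $S^d$ isotopic to the identity. Define
$$\Xi(t,\omega)=(t-4-\psi(\omega))\omega-\nabla\psi(\omega)\in\mathbb R^n.$$
This map embeds $[2,3]\times S^d$. Since $\partial_t\Xi=\omega$ and $\omega\cdot d_\omega\Xi=0$, it pulls the Euclidean metric back to a metric of the form $dt^2+h_t$.

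Let $\mathcal B\subset\mathbb R^n$ be the region enclosed by $\Xi(2,\cdot)$. Glue the ball $\{t\eta:0\le t\le3,\ \eta\in S^d\}$ to $\mathcal B$ by identifying $t\eta$ with $\Xi(t,\kappa\eta)$ for $2\le t\le3$. The result is $S^n$.

Give $\mathcal B$ the Euclidean metric. Extend it over the ball in the form $dt^2+h_t$, with $h_t=t^2h_{\rm round}$ for $t\le1$. Let $y_0$ be the centre of the ball. The rays $t\mapsto t\eta$ are unit-speed geodesics, and they continue through $\mathcal B$ as the straight lines $\Xi(t,\kappa\eta)$.

**Lemma 2.2.** Suppose that, in a Euclidean chart,
$$\exp_{y_0}(t\eta)=\Xi(t-\tau+4,\kappa_\tau\eta)\qquad(|t-\tau|\le\tfrac12),$$
where $\kappa_\tau$ is a diffeomorphism of $S^d$. Let $J_\tau$ be the absolute Jacobian of $\kappa_\tau^{-1}$. Under the hypothesis of Lemma 2.1,
$$\limsup_{\lambda\to\infty}\big\|E(e^{i\lambda\psi}J_\tau^{1/2})\big\|_{L^q(|X|\le R)}\le Ce^{\mu\tau},$$
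with $C$ independent of $R$ and $\tau$.

*Proof.* We use the Fourier integral description of the wave group for bounded times [DuG]. It shows that $K_{\tau,\lambda}$ is a semiclassical Lagrangian distribution associated with $(t,\eta)\mapsto\Phi_t(y_0,\eta)$, $|\eta|=1$. Its action is $t$. Its principal symbol is $\beta(t-\tau)|dt\,d\eta|^{1/2}$, up to a universal normalization and a Maslov factor.

The nondegenerate phase $\tau+x\cdot\omega+\psi(\omega)$ parametrizes the same Lagrangian. Indeed, its critical set is $x=\Xi(t-\tau+4,\omega)$, its value there is $t$, and the induced density is $dt\,d\omega$. Matching principal symbols gives, uniformly near $x=0$,
$$K_{\tau,\lambda}(x)=c_\tau\lambda^de^{i\lambda\tau}\int_{S^d}e^{i\lambda(x\cdot\omega+\psi(\omega))}J_\tau(\omega)^{1/2}\,d\omega+O_\tau(\lambda^{d-1}),$$
with $|c_\tau|=(2\pi)^{-d}$. Set $x=X/\lambda$ and apply Lemma 2.1. ∎

### Proof of Theorem A

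Take $\psi=0$, and let $\kappa$ be multiplication by $e^{-4}$ in stereographic coordinates. Then $\kappa^{-1}(-\omega)=-\kappa(\omega)$.

The geodesic leaving $y_0$ with velocity $\eta$ reaches $0\in\mathcal B$ at time $4$ with velocity $\kappa\eta$. It comes back along the ray with label $\kappa^{-1}(-\kappa\eta)=-\kappa^2\eta$. It therefore reaches $y_0$ at time $8$ with velocity $\kappa^2\eta$. So Lemma 2.2 applies with $\tau=4k$ and $\kappa_\tau=\kappa^k$. If the resolvent is bounded for a given $\mu$, then
$$\|E(J_\tau^{1/2})\|_q\le Ce^{\mu\tau},\qquad\tau=4,8,12,\dots$$

Put $\theta=e^{-\tau}$. The function $J_\tau^{1/2}$ is positive, and it is $\gtrsim\theta^{-d/2}$ on a cap of radius $\theta$. Let $\widehat\Psi\ge0$ be a bump adapted to a $\theta\times\dots\times\theta\times\theta^2$ box containing this cap. Then
$$\|\Psi\|_{q'}\lesssim\theta^{(n+1)/q},\qquad |\langle E(J_\tau^{1/2}),\Psi\rangle|\gtrsim\theta^{d/2}.$$
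Hence $\|E(J_\tau^{1/2})\|_q\gtrsim e^{\gamma(q)\tau}$. Letting $\tau\to\infty$ gives $\mu\ge\gamma(q)$.

This metric has $0<\Lambda<\infty$, since $\kappa$ has a repelling fixed point. Let $c_n$ be the reciprocal of its $\Lambda$. Replacing $g$ by $a^{-2}g$ multiplies both $P$ and $\Lambda$ by $a$, which gives the theorem. ∎

### Proof of Theorem B

Suppose that $E:L^\infty\to L^q$ is unbounded. We first find a compact set $\Omega$ with $E1_\Omega\notin L^q$.

The norms $\|E1_\Omega\|_q$ are unbounded over compact sets $\Omega$. Otherwise inner regularity and the layer-cake formula would show that $E$ is bounded. By rotation invariance, these norms are also unbounded over the compact subsets of any cap.

Take disjoint closed caps $\theta_j$ converging to a point $\omega_\infty$ outside all of them. Take Schwartz functions $\Psi_j$ with $\widehat\Psi_j=1$ on $\theta_j$ and $\widehat\Psi_j=0$ on the other caps. Choose compact sets $\Omega_j\subset\theta_j$ with $\|E1_{\Omega_j}\|_q\ge j\|\Psi_j\|_1$. The set $\Omega=\{\omega_\infty\}\cup\bigcup_j\Omega_j$ is compact, and $E1_{\Omega_j}=\Psi_j*E1_\Omega$. Therefore $E1_\Omega\notin L^q$.

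Now take $\kappa=\mathrm{id}$ and a small smooth $\psi\ge0$ whose zero set is $\Omega$. If $\mu_*<\infty$ for the resulting metric, Lemma 2.2 with $\tau=4$ gives
$$\limsup_{\lambda\to\infty}\|E(e^{i\lambda\psi})\|_{L^q(|X|\le R)}\le C\qquad\text{for all }R.$$
The averages $N^{-1}\int_N^{2N}e^{i\lambda\psi}\,d\lambda$ converge pointwise and boundedly to $1_\Omega$. Thus $\|E1_\Omega\|_q\le C$, a contradiction. ∎

## 3. Reduction of Theorem C to a fixed-time estimate

Let $r(x,y)$ denote Riemannian distance. Fix a small $r_0>0$ and $\beta_0\in C_c^\infty(r_0,2r_0)$ with integral $1$. Put
$$\Gamma(t)=\int_0^t\beta_0*\beta_0,\qquad \chi=\int\beta_0(t)e^{-\mu t}e^{it(\lambda-P)}\,dt,\qquad T_s=\chi e^{-isP}\chi.$$

Insert $1=(1-\Gamma)+\Gamma$ into (1.3). The first term is the local resolvent. By [SY, Theorem 2.1], it is uniformly bounded from $L^p$ to $L^q$ when $\frac1p-\frac1q=\frac2n$ and $\min(q,p')>q_*$.

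In the second term write $2\cos tP=e^{itP}+e^{-itP}$. For $\mu\ge\mu_0>0$, the contribution of $e^{itP}$ is a multiplier of size $O((\lambda+P)^{-N})$ for every $N$, and so is harmless. What remains is
$$\frac{i}{2(\lambda+i\mu)}\int_0^\infty e^{i\lambda s-\mu s}\,T_s\,ds. \tag{3.1}$$

The functions $\beta_0(t)e^{-\mu t}$, $\mu\ge0$, form a bounded subset of $C_c^\infty$. The following results of Sogge [So, Theorem 5.1.1 and Lemma 5.1.3] therefore hold uniformly in $\mu$:
$$\|\chi\|_{2\to\tilde q}+\|\chi\|_{\tilde q'\to2}\lesssim\lambda^{d/2-n/\tilde q}\qquad(q_c\le\tilde q\le\infty), \tag{3.2}$$
$$\chi(x,y)=\lambda^{d/2}e^{i\lambda r(x,y)}a(x,y)+O_{C^\infty}(\lambda^{-\infty}). \tag{3.3}$$
Here $a$ is bounded in $C^\infty$ and supported where $r(x,y)\asymp r_0$.

By Bourgain's factorization argument [Bo], the hypothesis of Theorem C implies that $E:L^q(S^d)\to L^q(\mathbb R^n)$ is bounded for all $q>q_0$. Polar coordinates and Hölder's inequality then give, for $0<\varrho\le\frac12$,
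$$\|G\|_q\lesssim\varrho^{1/q'}\|\widehat G\|_q\qquad\text{if }\operatorname{supp}\widehat G\subset\{||\xi|-1|\le\varrho\}. \tag{3.4}$$

Fix $\Lambda'>\Lambda(M)$ and write $L=e^{\Lambda's}$. From now on, implicit constants are independent of $\lambda,\mu,s$ and $f$. **Every exponent denoted by $C$ depends only on $n$.**

**Proposition 3.1.** Suppose that (3.4) holds for some $2<q\le q_c$. Put
$$H=(\lambda^{d/2}\|f\|_1)^{1-2/q}\,(\|\chi f\|_2+\|f\|_1)^{2/q}.$$
Then, for $q<q_2<\infty$,
$$\|T_sf\|_{q_2}\lesssim L^C\lambda^{d/2-n/q_2}H.$$

*Proof of Theorem C, assuming Proposition 3.1.* Consider $\lambda T_s$ on $M$ with the measure $\lambda^n\,d\mathrm{vol}$. Represent an $L^p\to L^q$ estimate by the point $(\alpha_1,\alpha_2)=(1/p',1/q)$. By (3.2), the operator has norm $O(1)$ on the square $[0,1/q_c]^2$.

If $|f|\le1_A$, then (3.2) gives
$$H\lesssim\lambda^{d/2-n\alpha_1}\mathrm{vol}(A)^{1-\alpha_1},\qquad\alpha_1=\frac2{q\tilde q}.$$
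Apply Proposition 3.1 with exponents close to $q_0$. It follows that $\lambda T_s$ is of restricted weak type, with norm $O(L^C)$, at each point of the rectangle
$$0<\alpha_1<\frac2{q_cq_0},\qquad0<\alpha_2<\frac1{q_0}.$$

Take geometric means with weights $1-\vartheta$ and $\vartheta$. We obtain the restricted weak bound $O(L^{C\vartheta})$ in the open rectangle with lower corner $0$ and upper corner
$$(1-\vartheta)\Big(\frac1{q_c},\frac1{q_c}\Big)+\vartheta\Big(\frac2{q_cq_0},\frac1{q_0}\Big).$$
The coordinates of this corner have sum
$$\frac{n-2}{n}+\frac2{n(n+1)}\Big[1-\vartheta n^2\Big(\frac1{q_*}-\frac1{q_0}\Big)\Big].$$

Now let $q$ be as in Theorem C. For $\vartheta=\gamma(q)/\gamma(q_0)$, the second coordinate of the corner equals $1/q$. By (1.2), the first exceeds $\frac{n-2}n-\frac1q=\frac1{p'}$. So for slightly larger $\vartheta$ the point $(1/p',1/q)$ is interior. Since $p<q$, the Marcinkiewicz theorem gives strong type there. In the original measure,
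$$\|T_s\|_{p\to q}\lesssim\lambda e^{C\vartheta\Lambda's}.$$
Hence (3.1) is uniformly bounded for $\mu\ge\mu_0>C\vartheta\Lambda'$. Let $\vartheta\downarrow\gamma(q)/\gamma(q_0)$ and $\Lambda'\downarrow\Lambda(M)$. ∎

The rest of the paper proves Proposition 3.1. Write
$$v=e^{-isP}\chi f,\qquad u=\chi v=T_sf,\qquad\varepsilon=\lambda^{-1/2}.$$
By (3.2), $\|v\|_2+\|f\|_1\lesssim H$. Consequently (3.2) and (3.3) give
$$\|u\|_\infty+\lambda^{-1}\|\nabla u\|_\infty+\lambda^{n/q_c}\|u\|_{q_c}\lesssim\lambda^{d/2}H. \tag{3.5}$$
This proves the proposition if $\lambda$ is bounded or if $L>\lambda^{1/10}$. We therefore assume that $\lambda$ is large and $L\le\lambda^{1/10}$.

A term is called *negligible* if it is $O(\lambda^{-N})$ for every $N$, times $\|f\|_1$ if it depends on $f$. Such terms are absorbed by $H$.

## 4. Wave packets

We use two standard facts about propagation for logarithmic times; see [BR] and [DyG, §3 and Appendix C]. First, on compact subsets of $T^*M\setminus0$,
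$$|\partial^\alpha\Phi_t|\lesssim_\alpha L^{|\alpha|}\qquad(|t|\le s+2). \tag{4.1}$$
Second, Egorov's theorem holds in the following form. For $h=1/\lambda$, $L\le h^{-1/10}$ and $\ell\in C_c^\infty(T^*M\setminus0)$,
$$e^{isP}\mathrm{Op}_h(\ell)e^{-isP}=\mathrm{Op}_h(\ell\circ\Phi_s+h^{4/5}\ell_s)+O(h^\infty). \tag{4.2}$$
Here $\ell_s$ is supported in a fixed compact set, and $|\partial^\alpha\ell_s|\lesssim h^{-|\alpha|/10}$.

Take a finite atlas with cutoffs satisfying $\sum_i\pi_i^2=1$. Take a real $\varphi\in C_c^\infty((-1,1)^n)$ with $\sum_{k\in\mathbb Z^n}\varphi(\cdot-k)^2=1$. In the $i$th chart, for $\nu=(z,\zeta)\in\varepsilon\mathbb Z^n\times\varepsilon\mathbb Z^n$, put
$$\phi_\nu(y)=(2\pi)^{-n/2}|g(y)|^{-1/4}\pi_i(y)\,\varphi\Big(\frac{y-z}\varepsilon\Big)e^{i\lambda\zeta\cdot(y-z)}.$$
We suppress $i$ and regard $\nu$ as a point of $T^*M$. Fourier series give
$$v=\sum_\nu b_\nu\phi_\nu,\qquad b_\nu=\varepsilon^{-n}\langle v,\phi_\nu\rangle,\qquad\sum_\nu|b_\nu|^2=\varepsilon^{-n}\|v\|_2^2. \tag{4.3}$$

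Substitute $y=z+\varepsilon Y$ in (3.3). Up to a negligible error,
$$\chi\phi_\nu=\varepsilon B_\nu,\qquad B_\nu(x)=e^{i\lambda r(x,z)}A_\nu\Big(x,\frac{\zeta+\partial_zr(x,z)}\varepsilon\Big). \tag{4.4}$$
The amplitudes $A_\nu$ are uniformly smooth in $x$, uniformly Schwartz in the second variable, and supported where $r(x,z)\asymp r_0$.

Unless $\frac12\le|\zeta|_g\le2$, integration by parts shows that $\chi\phi_\nu$ and $\chi^*\phi_\nu$ are $O((\lambda\langle\zeta\rangle)^{-\infty})$ in $C^\infty$. For such $\nu$, both $b_\nu$ and $B_\nu$ are negligible, and we discard them.

We have $b_\nu=\int b_\nu(y)f(y)\,dy$, where $b_\nu(y)=\varepsilon^{-n}\langle e^{-isP}\chi\delta_y,\phi_\nu\rangle$. Put
$$\mathcal L_y=\{\Phi_t(y,\eta):|\eta|=1,\ s\le t\le s+1\}.$$

**Lemma 4.1.** For every $N$,
$$|b_\nu(y)|\lesssim_N L^C\lambda^{d/2}\Big\langle\frac{\operatorname{dist}(\nu,\mathcal L_y)}{L\varepsilon}\Big\rangle^{-N}.$$
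In particular, $\sup_\nu|b_\nu|\lesssim L^C\lambda^{d/2}\|f\|_1$.

*Proof.* Call $e^{i\lambda\zeta\cdot(y-z)}\Psi((y-z)/\varepsilon)$ a packet at $\nu$ if $\Psi$ lies in a bounded set of Schwartz functions. Suppose that a symbol $\mathfrak a$ satisfies $|\mathfrak a(\nu)|\lesssim K$, and $\varepsilon^{|\alpha|}|\partial^\alpha\mathfrak a|\lesssim K$ for $|\alpha|\ge1$. Rescaling shows that $\mathrm{Op}_h(\mathfrak a)$ maps a packet at $\nu$ to $K$ times a packet at $\nu$, up to negligible errors.

Let $\ell$ be real, and choose the quantization so that $A=\mathrm{Op}_h(\ell)$ is self-adjoint. The preceding remark, (4.1) and (4.2) give, for every $j$,
$$\|(A-\ell(\nu))^j\phi_\nu\|_2\lesssim\varepsilon^{j+n/2},\qquad\|(A-\ell(\Phi_s\nu'))^je^{-isP}\phi_{\nu'}\|_2\lesssim(L\varepsilon)^j\varepsilon^{n/2}.$$
Write the number $\ell(\nu)-\ell(\Phi_s\nu')$ as $(A-\ell(\Phi_s\nu'))-(A-\ell(\nu))$, and expand its $N$th power. Let $\ell$ run over the components of an embedding of $\{\frac12\le|\xi|_g\le2\}$ into Euclidean space. We obtain
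$$\varepsilon^{-n}|\langle e^{-isP}\phi_{\nu'},\phi_\nu\rangle|\lesssim\Big\langle\frac{\operatorname{dist}(\nu,\Phi_s\nu')}{L\varepsilon}\Big\rangle^{-N}.$$
The computation behind (4.4) also gives
$$\varepsilon^{-n}|\langle\chi\delta_y,\phi_{\nu'}\rangle|\lesssim\lambda^{d/2}\Big\langle\frac{\operatorname{dist}(\nu',\Phi_{-s}\mathcal L_y)}{\varepsilon}\Big\rangle^{-N}.$$
Expand $\chi\delta_y$ in the frame and multiply these two bounds. Since $\Phi_{\pm s}$ are $O(L)$-Lipschitz, the product has the stated decay, and the sum over $\nu'$ costs $O(L^{4n})$. ∎

## 5. Two facts about caustics

Fix $0<\delta<1/100$ and put $D=\lambda^\delta L$. We write $A\lessapprox B$ for $A\lesssim_\delta D^CB$.

For $y\in M$, let
$$F(t,\eta)=\exp_y(t\eta),\qquad |\eta|=1,\quad s-1\le t\le s+2.$$
Let $\mathfrak s(t,\eta)$ be the least singular value of $dF$.

**Lemma 5.1.** Let $\varepsilon\le\rho\le1$.

1. For each $\eta$, the set $\{t:\mathfrak s(t,\eta)<\rho\}$ is covered by $O(L)$ intervals of length $\rho$.
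2. For each $x\in M$ and each constant $K$, the set
$$\{(t,\eta):r(F(t,\eta),x)\le KD\varepsilon,\ \mathfrak s(t,\eta)\ge\rho\}$$
is covered by $O_{\delta,K}(D^n)$ balls of radius $D\varepsilon/\rho$.

*Proof of (1).* We may assume that $L\rho$ is small. By the Gauss lemma, at each time $t_i$ in the set there is a normal Jacobi field with $Y_i(0)=0$, $|Y_i'(0)|=1$ and $|Y_i(t_i)|<\rho$. By (4.1), $|Y_i(t_i)|+|Y_i'(t_i)|\gtrsim1/L$. We may therefore renormalize so that
$$|Y_i'(t_i)|=1,\qquad|Y_i(t_i)|\lesssim L\rho.$$

All these fields vanish at $0$, so their Wronskians vanish. Hence
$$\langle Y_i(t_j),Y_j'(t_j)\rangle=\langle Y_i'(t_j),Y_j(t_j)\rangle=O(L\rho).$$
In a parallel frame, $Y_i(t_j)=(t_j-t_i)Y_i'(t_i)+O(L\rho+|t_j-t_i|^2)$. It follows that
$$|\langle Y_i'(t_i),Y_j'(t_j)\rangle|\lesssim\frac{L\rho}{|t_i-t_j|}+|t_i-t_j|.$$
There cannot be $d+1$ nearly orthogonal unit vectors in $\mathbb R^d$. So, for a large constant $K_0$, an interval of length $1/K_0$ contains at most $d$ points of the set that are $K_0L\rho$-separated. This proves (1).

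*Proof of (2).* We use the Yomdin–Gromov lemma [Bu]. It states that a compact semialgebraic subset of a unit cube is the union of boundedly many images of unit cubes under continuous maps that are $C^1$ in the interior, with derivatives bounded by $1$. The number of maps depends only on the dimension and on the complexity of the set.

Cover the parameter space by $O(D^n)$ coordinate cubes of side $1/D$. Consider one that meets our set. By (4.1), its image under $F$ lies in a normal coordinate ball centred at $x$. The Taylor polynomial $\widetilde F$ of degree $m$ approximates $F$ in $C^1$ with error $O(L\lambda^{-m\delta})$. Choose $m=m(\delta)$ so that this error is $O(\lambda^{-1})$.

On this cube our set is contained in the projection of
$$\Big\{\Big(w,\frac{\widetilde F(w)}{2KD\varepsilon}\Big):\ |\widetilde F(w)|\le2KD\varepsilon,\quad d\widetilde F(w)^{T}d\widetilde F(w)\ge c\rho^2\Big\}.$$
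This is a compact semialgebraic set of complexity $O_\delta(1)$. Along each of its Yomdin–Gromov charts,
$$\rho\,|dw|\lesssim|d\widetilde F\,dw|\lesssim D\varepsilon.$$
So each chart projects to a set of diameter $O(D\varepsilon/\rho)$. ∎

## 6. The estimate with a small loss

**Proposition 6.1.** For every $\delta>0$,
$$\|u\|_q\lesssim_\delta\lambda^\delta L^C\lambda^{d/2-n/q}H.$$

Since $\delta$ is arbitrary, it suffices to prove $\|u\|_q\lessapprox\lambda^{d/2-n/q}H$.

### Step 1. Localization

Write $x=(x',x_n)$ and $z=(z',z_n)$. By finite partitions, we may restrict $z$ to a small coordinate cube $V$ and assume that all the $B_\nu$ are supported in a small coordinate cube $U$.

After permuting coordinates, the short geodesics from $V$ to $U$ cross the hyperplanes $z_n=\text{const}$ and $x_n=\text{const}$ transversally. The mixed Hessian of $r$ has rank $d$, with left and right kernels along the geodesic. Hence $\partial_{x'}\partial_{z'}r$ is invertible, and we may assume that it is nearly constant on much larger cubes. On those cubes:

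- for fixed $x$ and $z_n$, the map $z'\mapsto\partial_{x'}r(x,z)$ is bi-Lipschitz;
- for fixed $z$, the functions $(\partial_{z'}r(x,z),x_n)$ are uniformly smooth coordinates in $x$.

The beam $B_\nu$ is negligible outside the tube
$$\mathcal T_\nu=\{x\in U:|\zeta+\partial_zr(x,z)|\le D\varepsilon\}.$$
We discard $\nu$ if this tube is empty.

Take an $\varepsilon$-net of points $y\in M$, and write $f=\sum_yf_y$ by assigning each point of $M$ to a nearest net point. Write $y\sim\nu$ if $\operatorname{dist}(\nu,\mathcal L_y)\le D\varepsilon$. By Lemma 4.1 and (4.1), the contribution of $f_y$ to $b_\nu$ is negligible unless $y\sim\nu$. After removing those contributions, we have weights $w_y\ge0$ with
$$|b_\nu|\le\sum_{y\sim\nu}w_y,\qquad W:=\sum_yw_y\lessapprox\lambda^{d/2}\|f\|_1.$$

We shall prove that, when $\nu$ ranges over one slice $z_n=\text{const}$,
$$\Big\|\sum_\nu b_\nu B_\nu\Big\|_q^q\lessapprox\lambda^{-n}\varepsilon^{-d(q-1)}W^{q-2}\sum_\nu|b_\nu|^2. \tag{6.1}$$
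This suffices. There are $O(1/\varepsilon)$ slices, so (4.3), (4.4) and Hölder's inequality give, up to negligible terms,
$$\|u\|_q^q\lessapprox\varepsilon\cdot\lambda^{-n}\varepsilon^{-d(q-1)}W^{q-2}\cdot\varepsilon^{-n}\|v\|_2^2\lessapprox\lambda^{dq/2-n}H^q.$$

### Step 2. Cutting the beams

Let $I_0$ be an interval of length $2^J\varepsilon$, comparable to the side of $U$, that contains the $x_n$-range of $U$. We use its dyadic subintervals of length at least $\varepsilon$.

For $y\sim\nu$, choose $\eta=\eta(y,\nu)$ so that $\Phi_t(y,\eta)$ lies within $D\varepsilon$ of $\nu$ for some $t\in[s,s+1]$. This geodesic then passes through a neighbourhood of $U$. We parametrize that arc by $x_n\in I_0$; the change of parameter is bi-Lipschitz.

Let $\mathcal W(y,\nu)$ consist of the maximal dyadic intervals $I$ such that either $|I|=\varepsilon$, or $\mathfrak s\ge|I|$ on the whole arc over $I$. These intervals partition $I_0$. If $I\ne I_0$, its parent contains a point where $\mathfrak s<2|I|$. By Lemma 5.1(1), $\mathcal W(y,\nu)$ has $O(L)$ intervals of each length. Hence $\#\mathcal W(y,\nu)\lessapprox1$.

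The partition depends on $y$, but we must keep the cancellation between different $y$ in $b_\nu$. We therefore distribute $b_\nu$ proportionally:
$$b_{\nu,I}=b_\nu\,\frac{\sum_{y\sim\nu,\ I\in\mathcal W(y,\nu)}w_y}{\sum_{y\sim\nu}w_y},$$
with $0/0=0$. Then $\sum_Ib_{\nu,I}1_I=b_\nu$ on $I_0$, and
$$\sum_I|b_{\nu,I}|^2\lessapprox|b_\nu|^2,\qquad|b_{\nu,I}|\le\sum_{y\sim\nu,\ I\in\mathcal W(y,\nu)}w_y. \tag{6.2}$$

Put $U_I=\{x\in U:x_n\in I\}$ and $u_I=\sum_\nu b_{\nu,I}B_\nu$. Then $\sum_\nu b_\nu B_\nu=\sum_I1_{U_I}u_I$, and each point lies in $O(\log\lambda)$ of the slabs $U_I$. So (6.1) follows from (6.2) and
$$\|u_I\|_{L^q(U_I)}^q\lessapprox\lambda^{-n}\varepsilon^{-d(q-1)}W^{q-2}\sum_\nu|b_{\nu,I}|^2. \tag{6.3}$$

### Step 3. Cells

Fix $I$, and put $\rho=|I|$ and $\sigma=\varepsilon/\rho$. Divide the slice of $V$ into cubes $\theta$ of side $\sigma$, and choose $z_\theta\in\theta\cap V$.

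Use the coordinates $(X,x_n)$, where $X=X_\theta(x)=\partial_{z'}r(x,z_\theta)$. The curves $X=\text{const}$ are the geodesics through $z_\theta$. The unit covector $\partial_zr(x,z_\theta)$ depends only on $X$. For $z\in\theta$,
$$\begin{aligned}r(x,z)&=r(x,z_\theta)+X\cdot(z'-z_\theta')+O(\sigma^2),\\ \partial_zr(x,z)&=\partial_zr(x,z_\theta)+O(\sigma).\end{aligned} \tag{6.4}$$
The error bounds hold for all $x$-derivatives as well.

In particular, $\partial_zr(x,z)$ changes by $O(\sigma\rho)=O(\varepsilon)$ when $x_n$ varies in $I$ with $X$ fixed. For fixed $x_n$, it is bi-Lipschitz in $X$.

Discard those $\nu$ whose tubes miss $U_I$. To each remaining $\nu$ we can then assign a *cell* $c=(\theta,X_c)$, with $z\in\theta$ and $X_c\in\varepsilon\mathbb Z^d$, such that
$$|\zeta+\partial_zr(x,z)|+D\varepsilon\asymp|X_\theta(x)-X_c|+D\varepsilon\qquad(x_n\in I). \tag{6.5}$$
Put
$$u_c=\sum_{\nu\in c}b_{\nu,I}B_\nu,\qquad m_c=\max_{\nu\in c}|b_{\nu,I}|,$$
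and omit the cells with $m_c=0$. On $U_I$, the function $u_c$ is negligible outside a box
$$\Box_c=\{x_n\in I,\ |X_\theta-X_c|\lesssim D\varepsilon\}.$$

### Step 4. The Euclidean estimate applies to each cell

We claim that
$$\|u_c\|_{L^q(U_I)}^q\lessapprox\lambda^{-n}\varepsilon^{-d(q-1)}\sum_{\nu\in c}|b_{\nu,I}|^q. \tag{6.6}$$

Cover $\Box_c$ by $O(D^d)$ boxes $\Box$ of dimensions $\varepsilon\times\dots\times\varepsilon\times\rho$ in $(X,x_n)$. Fix one of them, with centre $x_0$. Let $Z\in T_{x_0}M\cong\mathbb R^n$ be the affine function of $(X,x_n)$ with $Z(x_0)=0$ and $dZ(x_0)=\mathrm{id}$.

The vectors $\xi_z=\nabla_xr(x_0,z)$, $z\in\theta$, are unit vectors. They are $\gtrsim\varepsilon$-separated and lie within $O(\sigma)$ of $\xi_{z_\theta}$. In the variable $Z$, the long axis of $\Box$ points along $\xi_{z_\theta}$.

Our choice of scales gives $\lambda\sigma^2\rho^2=1$ and $\sigma\rho/\varepsilon=1$. By (4.4) and (6.4), it follows that on $2\Box$
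$$B_\nu=e^{i\Theta(x)}e^{i\lambda\xi_z\cdot Z}\widetilde A_\nu(x).$$
Here $\Theta$ is real and independent of $\nu$, and the $\widetilde A_\nu$ are bounded in $C^\infty$ once $\Box$ is rescaled to a unit cube.

Cut off $\widetilde A_\nu$ smoothly and expand it in a Fourier series. The coefficients are dominated by one summable sequence, independent of $\nu$. By (6.5), each $z$ occurs in $\lessapprox1$ indices of $c$. So (6.6) reduces to
$$\Big\|\sum_z c_ze^{i\lambda\xi_z\cdot Z}\Big\|_{L^q(\Box)}\lesssim\lambda^{-n/q}\varepsilon^{-d/q'}\|(c_z)\|_{\ell^q}$$
for arbitrary coefficients $c_z$.

To prove this, dilate by $\lambda$. Multiply the sum by a bump that is $\gtrsim1$ on $\lambda\Box$ and has Fourier support in the dual box, and call the product $G$. The dual box has dimensions $\varepsilon\times\dots\times\varepsilon\times\sigma\varepsilon$. Its translates by the $\xi_z$ have bounded overlap and lie within $O(\sigma\varepsilon)$ of the unit sphere. Thus
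$$\|\widehat G\|_q\lesssim(\sigma\varepsilon^n)^{-1/q'}\|(c_z)\|_{\ell^q}.$$
Now (3.4), with $\varrho\asymp\sigma\varepsilon$, gives the claim.

### Step 5. Each source point contributes few cells at a given point

Fix $x_n\in I$. Tile the $x'$-space by cubes $Q$ of side $\varepsilon$, with centres $x_Q$. Let $\mathcal C(Q)$ be the set of cells whose boxes meet $2Q\times\{x_n\}$. For each $\theta$ there are $\lessapprox1$ such cells. We claim that
$$\sum_{c\in\mathcal C(Q)}m_c\lessapprox W. \tag{6.7}$$

By (6.2), it suffices to fix $y$ and show that only $\lessapprox1$ cubes $\theta$ arise from indices $\nu\in c\in\mathcal C(Q)$ with $y\sim\nu$ and $I\in\mathcal W(y,\nu)$. If $\rho=\varepsilon$, there are only $O(1)$ cubes $\theta$ in all.

Suppose that $\rho>\varepsilon$, and put $x=(x_Q,x_n)$. By (6.5), such a $\nu$ lies within $O(D\varepsilon)$ of $(z,-\partial_zr(x,z))$. The geodesic from the latter point passes through $(x,\partial_xr(x,z))$. Let $\eta=\eta(y,\nu)$, and let $t$ be the time at which the arc chosen in Step 2 has last coordinate $x_n$. Then
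$$\operatorname{dist}\big(\Phi_t(y,\eta),(x,\partial_xr(x,z))\big)\lesssim D\varepsilon,\qquad\mathfrak s(t,\eta)\ge\rho.$$

By Lemma 5.1(2), these pairs $(t,\eta)$ lie in $O(D^n)$ balls of radius $D\sigma$. By (4.1), the covectors $\partial_xr(x,z)$ lie in $O(D^n)$ balls of radius $O(D^2\sigma)$. By Step 1, the same is true of the points $z$. This proves (6.7).

### Step 6. Summation

Let $\psi_Q$ be a bump equal to $1$ on $Q$ and supported in $2Q$. We have $\lambda\sigma\ge1/\varepsilon$. So by (4.4), the Fourier transform in $x'$ of $\psi_Qu_c$ is negligible outside the ball of radius $D\lambda\sigma$ about $\lambda\partial_{x'}r((x_Q,x_n),z_\theta)$.

For $c\in\mathcal C(Q)$, the doubles of these balls have overlap $\lessapprox1$. Interpolation between Plancherel's theorem and the triangle inequality in $L^\infty$ gives, up to negligible terms,
$$\|u_I\|_{L^q(Q)}\lessapprox\Big(\sum_{c\in\mathcal C(Q)}\|u_c\|_{L^q(2Q)}^{q'}\Big)^{1/q'}.$$
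Since $\frac1{q'}=(1-\frac2q)+\frac1q$, Hölder's inequality and (6.7) give
$$\|u_I\|_{L^q(Q)}^q\lessapprox W^{q-2}\sum_cm_c^{2-q}\|u_c\|_{L^q(2Q)}^q.$$
Sum over $Q$ and integrate over $x_n\in I$. Then apply (6.6) and the bound $|b_{\nu,I}|^q\le m_c^{q-2}|b_{\nu,I}|^2$. This yields (6.3) and proves Proposition 6.1. ∎

## 7. Removing the loss

For $\alpha>0$, put $\Omega_\alpha=\{x:|u(x)|>\alpha\lambda^{d/2}H\}$.

**Proposition 7.1.** For every $\delta>0$ there is $\delta'>0$ such that
$$\mathrm{vol}(\Omega_\alpha)\lesssim_\delta L^C\lambda^{-n}\alpha^{-q-\delta}\qquad(\lambda^{-\delta'}\le\alpha\le1).$$

### Step 1. A sparse cover

Let $\mathcal X$ be a maximal $\lambda^{-1}$-separated subset of $\Omega_\alpha$. By the gradient bound in (3.5), $|u|\ge\frac12\alpha\lambda^{d/2}H$ on a ball of radius $c\alpha/\lambda$ about each point of $\mathcal X$. The $L^{q_c}$ bound in (3.5) then gives
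$$\#\mathcal X\le N:=K\alpha^{-n-q_c}$$
for a large constant $K$.

Fix an integer $k\ge(n+q_c)/\delta$. Put $R_0=N$ and $R_{i+1}=(NR_i^{n+1})^2$. Choose $\delta'<1/4$ so small that $R_k\le\lambda^{1/4}$ for large $\lambda$.

Let $n_i(x)=\#(\mathcal X\cap B(x,R_i/\lambda))$. For each $x\in\mathcal X$ there is an index $i<k$ with $n_{i+1}(x)\le N^{1/k}n_i(x)$. Among the points with a given index $i$, choose a maximal $3R_i/\lambda$-separated subset, and order it by decreasing $n_i$.

Each selected point $x$ has at most $N^{1/k}$ predecessors within distance $R_{i+1}/(2\lambda)$. Indeed, their balls of radius $R_i/\lambda$ are disjoint, lie in $B(x,R_{i+1}/\lambda)$, and each contain at least $n_i(x)$ points of $\mathcal X$.

Greedy colouring now covers $\Omega_\alpha$ by $O(kN^{1/k})$ families of balls $B(x_j,4R/\lambda)$. Each family has at most $N$ members, a common $R\le\lambda^{1/4}$, and centres satisfying
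$$\lambda\,r(x_j,x_l)\ge\tfrac12(NR^{n+1})^2\qquad(j\ne l). \tag{7.1}$$
Splitting each family into $O(1)$ parts, we may assume that its diameter is much smaller than $r_0$.

Since $N^{1/k}\lesssim\alpha^{-\delta}$, it suffices to show that the part of $\Omega_\alpha$ covered by one family has volume $O(L^C\lambda^{-n}\alpha^{-q})$.

### Step 2. Linearization

Identify $T_{x_j}M$ isometrically with $\mathbb R^n$, and put $\xi_j(y)=\nabla_xr(x_j,y)\in S^d$. Choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $B(0,4)$ and $\operatorname{supp}\widehat\psi\subset B(0,1)$. Define
$$G_j(X)=S_jv(X)=\psi(X/R)\int e^{i\lambda r(x_j,y)+iX\cdot\xi_j(y)}a(x_j,y)v(y)\,dy.$$
By (3.3) and Taylor's formula, for $|X|\le4R$,
$$\lambda^{-d/2}|u(\exp_{x_j}(X/\lambda))|\le|G_j(X)|+O(R^2\lambda^{-1}H).$$
The error is at most $\alpha H/2$. By Chebyshev's inequality, it remains to prove
$$\sum_j\|G_j\|_q^q\lesssim L^CH^q. \tag{7.2}$$

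### Step 3. An $L^2$ bound

We claim that
$$\sum_j\|G_j\|_2^2\lesssim R\|v\|_2^2. \tag{7.3}$$
In polar coordinates about $x_j$, we have $G_j=\psi(\cdot/R)Eh_j$ with $\|h_j\|_{L^2(S^d)}\lesssim\|v\|_2$. Plancherel's theorem gives $\|S_jS_j^*\|\lesssim R$.

For $j\ne l$, the kernel of $S_jS_l^*$ is
$$\psi(X/R)\overline{\psi(X'/R)}\int e^{i\lambda(r(x_j,y)-r(x_l,y))}e^{iX\cdot\xi_j(y)-iX'\cdot\xi_l(y)}a(x_j,y)\overline{a(x_l,y)}\,dy.$$
The normalized phase $(r(x_j,y)-r(x_l,y))/r(x_j,x_l)$ is bounded in $C^\infty$ and is $C^2$-close to $e\cdot\xi_j(y)$ for a unit vector $e$. In polar coordinates, the latter is a height function on the sphere. So at each point either its gradient or its Hessian is bounded below.

Van der Corput's lemma [St, Chapter VIII, Proposition 5] bounds the integral by a constant times
$$(1+|X|+|X'|)\,(\lambda r(x_j,x_l))^{-1/2}.$$
By (7.1),
$$\|S_jS_l^*\|\lesssim R^{n+1}(\lambda r(x_j,x_l))^{-1/2}\lesssim N^{-1}.$$
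Schur's test for the matrix $(S_jS_l^*)$ proves (7.3).

### Step 4. A bound on the Fourier transform

We have
$$\widehat G_j(\xi)=R^n\int e^{i\lambda r(x_j,y)}\,\widehat\psi\big(R(\xi-\xi_j(y))\big)a(x_j,y)v(y)\,dy.$$
This function is supported within $1/R$ of the unit sphere.

Insert the expansion (4.3). For fixed $\xi$, only $O(R^{-d}\varepsilon^{-n})$ centres $z$ contribute. Since $R\varepsilon\le1$, the amplitude is smooth at scale $\varepsilon$. So the integral against $\phi_{(z,\zeta)}$ is
$$O\Big(\varepsilon^n\big\langle(\zeta+\partial_zr(x_j,z))/\varepsilon\big\rangle^{-n-1}\Big).$$
Summing over $\zeta$ and $z$, and using Lemma 4.1, we get
$$\|\widehat G_j\|_\infty\lesssim R\sup_\nu|b_\nu|\lesssim RL^C\lambda^{d/2}\|f\|_1. \tag{7.4}$$

Finally, (3.4), (7.3) and (7.4) give
$$\sum_j\|G_j\|_q^q\lesssim R^{1-q}\sup_j\|\widehat G_j\|_\infty^{q-2}\sum_j\|G_j\|_2^2\lesssim L^C(\lambda^{d/2}\|f\|_1)^{q-2}\|v\|_2^2\le L^CH^q.$$
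This is (7.2), and Proposition 7.1 is proved. ∎

### Proof of Proposition 3.1

Choose $0<\delta<q_2-q$, and let $\delta'$ be given by Proposition 7.1. For $\alpha<\lambda^{-\delta'}$, apply Proposition 6.1 with loss $\lambda^{\delta\delta'/q}$. Chebyshev's inequality gives
$$\mathrm{vol}(\Omega_\alpha)\lesssim L^C\lambda^{\delta\delta'-n}\alpha^{-q}\le L^C\lambda^{-n}\alpha^{-q-\delta}.$$
Together with Proposition 7.1, this gives the same bound for all $0<\alpha\le1$. By (3.5), $\Omega_\alpha$ is empty once $\alpha$ exceeds a constant. Therefore
$$\|u\|_{q_2}^{q_2}\lesssim L^C\lambda^{-n}(\lambda^{d/2}H)^{q_2}\int_0^1\alpha^{q_2-q-\delta-1}\,d\alpha,$$
and the integral converges. This proves Proposition 3.1 and completes the proof of Theorem C. ∎
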